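\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}
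\title{Local universality of planar symplectic ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local universality for planar symplectic ensembles with general potentials. On the real line we obtain the bulk, free edge, soft/hard edge and hard edge scaling limits, and the almost-Hermitian bulk and edge scaling limits, all previously derived for exactly solvable models. In each case the pre-kernel has the Wronskian form proposed by Byun, Ebke and Seo, and the same functions give the kernel of the complex counterpart. Away from the real line the limits are determinantal. The proofs rest on a positivity property of the Toeplitz operator with symbol $\im\zeta$, which transfers scaling limits from the complex to the symplectic symmetry class.
\end{abstract}
\maketitle

\section{Introduction}

The planar symplectic ensemble with potential $Q$ is the random configuration $\{\zeta_j\}_{j=1}^N$ with law
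\begin{equation}\label{Gibbs}
\frac1{Z_N}\prod_{j>k}|\zeta_j-\zeta_k|^2|\zeta_j-\bar\zeta_k|^2\prod_{j=1}^N|\zeta_j-\bar\zeta_j|^2e^{-NQ(\zeta_j)}\,dA(\zeta_j),\qquad dA(\zeta):=\tfrac1\pi d^2\zeta .
\end{equation}
We allow $Q:\C\to\R\cup\{+\infty\}$ to depend on $N$. It is always assumed to be lower semicontinuous and finite on some open set, with $Q(\bar\zeta)=Q(\zeta)$ and $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|>4+2/N$. The choice $Q=|\zeta|^2$ gives the symplectic Ginibre ensemble. The \emph{complex counterpart} of \eqref{Gibbs} is the determinantal ensemble of $2N$ points with density proportional to $\prod_{j>k}|\lambda_j-\lambda_k|^2\prod_je^{-NQ(\lambda_j)}$. The two ensembles have the same equilibrium measure, whose support $S$ is the droplet.

To study local statistics, we choose a centre $p_N$, a scale $\gamma_N>0$ and an angle $\theta$, and put
\begin{equation}\label{rescale}
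\zeta=p_N+e^{i\theta}\gamma_Nz,\qquad z=x+iy,\qquad \varphi_N(z):=NQ(\zeta).
\end{equation}
Let $R_{N,k}$ and $\widehat R_{N,k}$ be the $k$-point functions, with respect to $dA(z)$, of \eqref{Gibbs} and of its complex counterpart.

Byun, Ebke and Seo \cite{BES} computed four limits of $R_{N,k}$ at real points: the almost-Hermitian bulk and edge limits of the elliptic Ginibre ensemble, and the soft/hard and hard edge limits of the Ginibre ensemble in a disc. Like the Ginibre limits in \cite{ABK}, these can be written as
\begin{equation}\label{Pf}
R_k=\prod_{j=1}^k(\bar z_j-z_j)\,\omega(z_j)\,
\Pf\begin{bmatrix}\kappa(z_j,z_l)&\kappa(z_j,\bar z_l)\\ \kappa(\bar z_j,z_l)&\kappa(\bar z_j,\bar z_l)\end{bmatrix}_{j,l=1}^k
\end{equation}
with a weight $\omega$ and a pre-kernel of Wronskian form
\begin{equation}\label{Wr}
\kappa(z,w)=\frac12\int_EW(f_w,f_z)(u)\,du,\qquad W(f,g):=fg'-gf'.
\end{equation}
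They observed that the corresponding limit of $\widehat R_{N,k}$ is
\begin{equation}\label{det}
\widehat R_k=\prod_{j=1}^k\omega(z_j)\,\det[\KK(z_j,z_l)]_{j,l=1}^k,\qquad \KK(z,w)=\int_Ef_z'(u)f_{\bar w}'(u)\,du .
\end{equation}
(We have absorbed constants into $f_z$ and Gaussian factors into $\omega$.) They then asked the following.
\begin{itemize}
\item \textbf{Question 1.} Does the structure \eqref{Wr} persist for general potentials?
\item \textbf{Question 2.} If so, is the complex counterpart always described by \eqref{det}?
\end{itemize}

For complex ensembles, universality is known in the bulk \cite{Berman,AHM} and at regular free edges \cite{HW}. Cronvall and Wennman \cite{CW} treated free, soft/hard and hard edges for real-analytic data, and the almost-Hermitian bulk is the subject of the recent work \cite{Ameur}. Symplectic ensembles have instead been handled model by model. Besides \cite{ABK,BES}, we mention the elliptic \cite{Kanzieper,AP,BE}, induced \cite{BC}, spherical \cite{BF}, truncated \cite{KL} and Wishart \cite{BN} ensembles, and most recently products of induced Ginibre matrices \cite{AAL}, where non-real points are also covered. These works depend on explicit skew-orthogonal polynomials. To our knowledge, universality for general potentials has been open even in the bulk.

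In this paper we prove it in all the regimes named above, and answer both questions affirmatively there.

\section{Discussions of main results}

We write $\Delta=\partial\bar\partial$ and $\mathbb H_-=\{x<0\}$. In the \emph{real regime}, $p_N\in\R$ and $e^{i\theta}=\pm1$. In the \emph{non-real regime}, $\beta_N:=\im p_N/\gamma_N\to+\infty$.

Each universality class below consists of a domain $\Omega$, a weight $\omega$, an open interval $E$ and functions $e_z$ on $E$. We set $f_z(u):=\int_{\inf E}^ue_z(v)\,dv$. In the first three classes $\Omega=\C$ and $\omega=e^{-4y^2}$, and we also record a set $\sS$, the limiting droplet. Here $c>0$.
\begin{itemize}
\item[(I)] \emph{Plane, half-plane or vertical strip:} $E\neq\emptyset$ is arbitrary, $\sS=\{x\in\overline E\}$, and
\[e_z(u)=2\pi^{-1/4}e^{-2(z-u)^2}.\]
\item[(II)] \emph{Horizontal strip:} $E=\R$, $\sS=\{|y|\le c/2\}$, and
\[e_z(u)=\sqrt2\,\pi^{-3/4}\int_{-c}^ce^{-s^2/2}\cos(2s(z-u))\,ds.\]
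The integrals defining $f_z$ and $\kappa$ are improper in this class.
\item[(III)] \emph{Parabola:} $E=(-\infty,0)$, $\sS=\{x\le-2y^2/c^3\}$, and
\[e_z(u)=2^{3/2}\pi^{1/4}c\,e^{c^3(z-u)+c^6/12}\Ai\big(2c(z-u)+c^4/4\big).\]
\item[(IV)] \emph{Soft/hard edge:} $\Omega=\mathbb H_-$, $\omega=e^{-4y^2}$, $E=(-\infty,0)$, and
\[e_z(u)=2^{3/2}\pi^{-1/4}e^{-2(z-u)^2}/\sqrt{\erfc(2u)}.\]
\item[(V)] \emph{Hard edge:} $\Omega=\mathbb H_-$, $\omega=1$, $E=(0,\frac12)$, and $e_z(u)=4\sqrt u\,e^{4uz}$.
\end{itemize}
Classes (II)--(V) are the limits in Theorems 2.1--2.4 of \cite{BES}.

We say that the ensemble \emph{has the scaling limit} of a given class if the following holds for every $k$, locally uniformly in $\Omega^k$. First, $\widehat R_{N,k}\to\widehat R_k$. Second, $R_{N,k}\to R_k$ in the real regime, and $R_{N,k}\to2^{-k}\widehat R_k$ in the non-real regime. The factor $2^{-k}$ appears because \eqref{Gibbs} lists one point of each conjugate pair.

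\subsection{Free boundary ensembles}
Our first result says that the local statistics are determined by the microscopic shape of the droplet. Let $\sS_N$ denote $S$ in the coordinate $z$.

\begin{thm}\label{Thm_free}\textbf{\textup{(Free boundary scaling limits)}}
In either regime, let $\gamma_N\le1$ and suppose that for some $C,\eps>0$:
\begin{itemize}
\item[(F1)] $\varphi_N$ is $C^2$ with $\Delta\varphi_N\le C$ for $|z|<N^\eps$, and $\Delta\varphi_N\to2$ locally uniformly;
\item[(F2)] $|Q(\zeta)-Q(\eta)|\le1/N$ whenever $\zeta\in S$ and $|\zeta-\eta|\le N^{-C}$;
\item[(F3)] $\one_{\sS_N}\to\one_\sS$ in $L^1_{\rm loc}$ for some set $\sS$ of infinite area.
\end{itemize}
Then, after a rigid motion of the $z$-plane, $\sS$ agrees up to a null set with one of the sets in \textup{(I)--(III)}, and the ensemble has the corresponding scaling limit. In the real regime the motion has the form $z\mapsto\pm z+x_0$ with $x_0\in\R$. If $\sS=\C$, then \textup{(F2)} is not needed.
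\end{thm}

For a fixed potential the hypotheses are immediate, and we obtain the following.

\begin{cor}\label{Cor}\textbf{\textup{(Bulk and edge universality)}}
Let $Q$ and $p_N=p$ be fixed, with $\im p\ge0$. Suppose that $Q$ is $C^2$ near $p$ with $\Delta Q(p)>0$, and let $\gamma_N=\sqrt{2/(N\Delta Q(p))}$.
\begin{itemize}
\item[(a)] If $p$ is an interior point of $S$, the scaling limit is \textup{(I)} with $E=\R$.
\item[(b)] Suppose that $Q$ is H\"older continuous near $S$, and that near $p$ the droplet is one side of a $C^1$ arc through $p$ with outer normal $e^{i\theta}$. Then the scaling limit is \textup{(I)} with $E=(-\infty,0)$.
\end{itemize}
\end{cor}

\subsection{Almost-Hermitian ensembles}
Let $V\in C^3(\R)$ satisfy $\liminf_{|s|\to\infty}V(s)/\log|s|>4$, and consider
\begin{equation}\label{QAH}
Q(\zeta)=V(\re\zeta)+(\im\zeta)^2/t_N,\qquad\gamma_N=2\sqrt{t_N/N},\qquad\theta=0.
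\end{equation}
Let $\mu_V$ be the equilibrium measure of the potential that equals $V$ on $\R$ and $+\infty$ elsewhere (see Section~\ref{Sec_pre}), and put
\[
\Phi(s):=\frac{V'(s)^2}{16}-\frac12\int\frac{V'(s)-V'(s')}{s-s'}\,d\mu_V(s').
\]
The density of $\mu_V$ is $\pi^{-1}\sqrt{\max(-\Phi,0)}$, cf.\ \cite{DKM}. Thus the conditions below describe a bulk point and a regular right edge.

\begin{thm}\label{Thm_AH}\textbf{\textup{(Almost-Hermitian universality)}}
Let $Q$ be given by \eqref{QAH} and let $\alpha\in(0,\infty)$.
\begin{itemize}
\item[(a)] If $Nt_N\to\alpha$, $p_N\to p$ along $\R$, and $\Phi(p)<0$, the scaling limit is \textup{(II)} with $c=2\sqrt{\alpha|\Phi(p)|}$.
\item[(b)] Let $Nt_N^3\to\alpha$ and $\Phi(b)=0<\Phi'(b)$. Let $p_N$ be the largest real part of a point of $S$ in a small fixed neighbourhood of $b$. Then $p_N\to b$, and the scaling limit is \textup{(III)} with $c^3=4\sqrt\alpha\,\Phi'(b)$.
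\end{itemize}
\end{thm}

After a dilation, the elliptic potential is the case $V(s)=s^2/2$, $t_N=2(1-\tau)/(1+\tau)$. Then $\Phi(s)=s^2/16-1/2$, and we recover Theorems 2.1 and 2.2 of \cite{BES} with their constants. For the complex counterpart, (b) extends the limit found by Bender \cite{Bender} to general $V$. We claim no novelty for the complex half of (a), cf.\ \cite{Ameur,AB}.

\subsection{Ensembles with boundary confinement}
Let $\Sigma$ be the closure of an open set that is symmetric in $\R$ and lies on one side of finitely many disjoint $C^2$ Jordan curves, which form its boundary. Given a fixed potential $Q_0$, let $Q=Q_0$ on $\Sigma$ and $Q=+\infty$ elsewhere. The obstacle function $\check Q$ is recalled in Section~\ref{Sec_pre}.

\begin{thm}\label{Thm_wall}\textbf{\textup{(Soft/hard and hard edge universality)}}
Suppose that $Q_0$ is $C^2$ near the droplet $S$ of $Q$. Let $p_N=p\in\partial\Sigma$ with $\im p\ge0$, and let $e^{i\theta}$ be the outer normal of $\Sigma$ at $p$.
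\begin{itemize}
\item[(a)] If $\Sigma$ is the droplet of $Q_0$ and $\Delta Q_0(p)>0$, then with $\gamma_N=\sqrt{2/(N\Delta Q_0(p))}$ the scaling limit is \textup{(IV)}.
\item[(b)] Suppose that $S=\Sigma$ near $p$, and that the outer normal derivative $\lambda$ of $\check Q-Q_0$ at $p$, taken from outside $\Sigma$, is positive. Then with $\gamma_N=4/(\lambda N)$ the scaling limit is \textup{(V)}.
\end{itemize}
\end{thm}

For $Q_0=|\zeta|^2$ and a centred disc $\Sigma$, this gives Theorems 2.3 and 2.4 of \cite{BES}.

\subsection{The transfer principle}
These theorems come from a statement that does not refer to any particular limit. Let $\Omega$ be $\C$ or $\mathbb H_-$, and let $\omega=e^{-\varphi}$, where $\varphi\in C^2(\Omega)$ has bounded Laplacian. Let $A^2(\omega)$ be the space of holomorphic functions in $L^2(\omega):=L^2(\Omega,\omega\,dA)$. Let $\HH\subset A^2(\omega)$ be a closed infinite-dimensional subspace with reproducing kernel $\KK$. On
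\[
\VV:=\{h\in\HH:\ yh\in L^2(\omega)\}
\]
define $Th$ as the orthogonal projection of $yh$ onto $\HH$.

\begin{thm}\label{Thm_transfer}\textbf{\textup{(From complex to symplectic ensembles)}}
Assume the following.
\begin{itemize}
\item[(T1)] There are polynomials $\Gamma_N$, with real coefficients in the real regime, such that $\omega_N:=e^{-\varphi_N+2\re\Gamma_N}\to\omega$ locally uniformly in $\Omega$. Moreover $\widehat R_{N,1}(z)\to\omega(z)\KK(z,z)$ in $\Omega$.
\item[(T2)] Either $\Omega=\C$ and $\HH=A^2(\omega)$, or both of the following hold: $\widehat R_{N,1}\le C(1+|z|)^C$ a.e.\ in $\C$, uniformly in $N$; and $qh\in\HH$ whenever $h\in\HH$, $q$ is a polynomial and $qh\in L^2(\omega)$.
\end{itemize}
Then the following limits hold locally uniformly in $\Omega^k$.
\begin{itemize}
\item[(a)] In the real regime, if $T$ is injective, $R_{N,k}$ converges to a limit of the form \eqref{Pf}, with $\kappa$ depending only on $\omega$ and $\HH$.
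\item[(b)] In the non-real regime, if $\{g\in\HH:zg\in\HH\}$ is dense in $\HH$, then $R_{N,k}\to\prod_j\omega(z_j)\det[\frac12\KK(z_j,z_l)]$.
\end{itemize}
\end{thm}

In each of the classes (I)--(V), $T$ turns out to be $\frac i4\frac{d}{du}$. The inverse of $\frac d{du}$ has kernel $\frac12\sgn(u-v)$, and this is the origin of the Wronskian.

\begin{rmk*}[Methods and scope]
Our starting point, the identity \eqref{repro}, is a general form of the differential equations in \cite{ABK,BE}. It was anticipated in \cite{BES} that such an identity, combined with complex universality, should lead to symplectic universality; see \cite{Widom} for a Hermitian analogue. The difficulty is to control the inverse of an indefinite operator. This is done by Lemma~\ref{Lem_pos} and Proposition~\ref{Prop_stab}. On the complex side, we take the Paley--Wiener approach to upper bounds from \cite{CW}, and the use of $\bar\partial$-estimates for lower bounds from \cite{Berman,AHM}.

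Our theorems on general potentials do not cover points where $\Delta Q$ vanishes or blows up, nor limiting droplets of finite area. We give no rates of convergence.
\end{rmk*}

\subsection*{Organisation of the paper}
Section~\ref{Sec_pre} contains preliminaries and the positivity lemma. Theorem~\ref{Thm_transfer} is proved in Section~\ref{Sec_transfer}. In Section~\ref{Sec_classes} we analyse the five limiting spaces. Section~\ref{Sec_limits} contains the proofs of Theorems~\ref{Thm_free}, \ref{Thm_AH} and \ref{Thm_wall}.

\section{Preliminaries}\label{Sec_pre}

The equilibrium measure $\mu_Q$ minimises $\iint\log|\zeta-\eta|^{-1}d\mu\,d\mu+\frac12\int Q\,d\mu$ over probability measures. The obstacle function is $\check Q(\zeta)=4\int\log|\zeta-\eta|\,d\mu_Q(\eta)+\text{const}$, with the constant fixed by (P1). We use two standard facts, see \cite[Theorems I.1.3 and III.2.1]{ST} and \cite{HM}.
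\begin{itemize}
\item[(P1)] $\check Q\le Q$ quasi-everywhere, with equality quasi-everywhere on $S$. On an open set where $Q$ is $C^2$, the function $\check Q$ is locally $C^{1,1}$, equals $Q$ on $S$, and $\Delta\check Q=2\,d\mu_Q/dA=\one_S\Delta Q$.
\item[(P2)] If $\deg P\le2N$ and $|P|^2\le Me^{NQ}$ on $S$, then $|P|^2\le Me^{N\check Q}$ on $\C$. In particular $|P|^2\le Me^{NQ}$ a.e.
\end{itemize}
Let $f$ be holomorphic and $r^2\Delta\varphi\le C$ in a disc $B$ with centre $z_0$ and radius $r$. Then $\log|f|^2-\varphi+C|z-z_0|^2/r^2$ is subharmonic, and Jensen's inequality gives
\begin{equation}\label{submean}
|f(z_0)|^2e^{-\varphi(z_0)}\le C'\min\Big\{r^{-2}\int_B|f|^2e^{-\varphi}dA,\ \ r^{-4}\int_By^2|f|^2e^{-\varphi}dA\Big\}.
\end{equation}
For the second bound, note that the mean of $\log(y^2/r^2)$ over $B$ is bounded below by an absolute constant.

By \cite{Kanzieper}, the unscaled correlation functions of \eqref{Gibbs} have the form \eqref{Pf} with weight $e^{-NQ}$ and an antisymmetric pre-kernel $\varkappa_N$, a polynomial of degree less than $2N$ in each variable. The skew-symmetric form in \cite[Section 3]{BES} equals $4i\int\im\zeta\,f(\zeta)g(\bar\zeta)e^{-NQ}dA$. Hence the expansion of $\varkappa_N$ in skew-orthogonal polynomials says that
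\begin{equation}\label{repro}
\int\im\zeta\;\varkappa_N(\zeta,\bar\eta)\overline{P(\zeta)}\,e^{-NQ(\zeta)}dA(\zeta)=\tfrac i4\overline{P(\eta)},\qquad\deg P<2N.
\end{equation}
Integrating out $N-1$ points in \eqref{Gibbs} and polarising gives $\varkappa_N(\zeta,\eta)=c_N(\zeta-\eta)\,\mathbb E[\chi(\zeta)\chi(\eta)]$. Here $c_N>0$ and $\chi(\zeta)=\prod_{j<N}(\zeta-\zeta_j)(\zeta-\bar\zeta_j)$, for the ensemble of $N-1$ points with the same weight. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\varkappa_N(\zeta,\eta)|^2\le\frac{|\zeta-\eta|^2}{4|\im\zeta\,\im\eta|}\,|\varkappa_N(\zeta,\bar\zeta)\varkappa_N(\eta,\bar\eta)|.
\end{equation}

We now rescale. In the real regime we may take $\theta=0$, by reflecting $Q$. Given a polynomial $\Gamma_N$, let
\[
\HH_N:=\{e^{-\Gamma_N}P:\ \deg P<2N\}\subset L^2(\C,\omega_N\,dA),
\]
with norm $\|\cdot\|_N$ and reproducing kernel $\KK_N$. Then $\widehat R_{N,1}(z)=\omega_N(z)\KK_N(z,z)$. If $f\in\HH_N$ vanishes at $a$, then $f/(z-a)\in\HH_N$. Put $Y_N(z):=\im\zeta/\gamma_N$ and, with $\eta$ corresponding to $w$ under \eqref{rescale},
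\[
M_N(z,w):=-4i\gamma_N^3e^{-\Gamma_N(z)-\overline{\Gamma_N(w)}}\varkappa_N(\zeta,\bar\eta).
\]
Then \eqref{repro} becomes
\begin{equation}\label{reproN}
\langle Y_NM_N(\cdot,w),g\rangle_N=\overline{g(w)},\qquad g\in\HH_N.
\end{equation}
In the real regime $Y_N=y$, and $R_{N,k}$ is given by \eqref{Pf} with weight $\omega_N$ and the antisymmetric pre-kernel $\kappa_N(z,w):=\frac i4M_N(z,\bar w)$.

Let $\ell_N=1$ in the real regime and $\ell_N=\beta_N$ in the non-real regime. Set
\[
\xi:=\frac{\zeta-\re p_N}{\ell_N\gamma_N},\qquad\sigma_N:=\frac{|\im\xi|}{\sqrt{1+|\xi|^2}}\le1,\qquad\text{so that }\im\xi=Y_N/\ell_N.
\]
In the real regime $\xi=z$. In the non-real regime $\xi=i+e^{i\theta}z/\beta_N$, so $\sigma_N\to2^{-1/2}$ locally uniformly, and $\sigma_N\ge|Y_N|/(2|Y_N|+3|z|)$ because $\beta_N\le|Y_N|+|z|$. In both cases
\begin{equation}\label{sigma}
\min(1,|Y_N|)\le3(1+|z|)\,\sigma_N.
\end{equation}

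The next lemma uses only the symmetry of $Q$ and the fact that $2N$ is even.

\begin{lem}\label{Lem_pos}\textup{(Positivity)}
For every $F\in\HH_N$ there is $G\in\HH_N$ such that
\[
\ell_N^{-1}\im\langle Y_NF,G\rangle_N=\|\sigma_NF\|_N^2+\|\sigma_NG\|_N^2.
\]
\end{lem}
\begin{proof}
Remove the factor $e^{-\Gamma_N}$ and regard $F$ as a polynomial in $\xi$. The underlying measure is invariant under $\xi\mapsto\bar\xi$.

Suppose first that $F$ has real coefficients. Then $F=(A\xi-B)h$ with $A,B\in\R$, $A^2+B^2=1$, and $h$ a real polynomial of degree at most $2N-2$. Indeed, if $\deg F=2N-1$ then $F$ has a real zero, and otherwise we take $A=0$. Let $G=(B\xi+A)h$. Then
\[
\im(F\overline G)=|h|^2\im\xi,\qquad|F|^2+|G|^2=(1+|\xi|^2)|h|^2 .
\]
Thus both sides of the claimed identity equal $\|h\im\xi\|_N^2$.

In general write $F=F_1+iF_2$ with real polynomials $F_j$, and take $G=G_1+iG_2$. For real polynomials $f,g$, symmetry makes $\langle\sigma_Nf,\sigma_Ng\rangle_N$ real and $\langle Y_Nf,g\rangle_N$ purely imaginary. So the cross terms contribute to neither side.
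\end{proof}

\section{Proof of the transfer principle}\label{Sec_transfer}

\subsection{Strategy of the proof: compactness and stability}
Assume (T1) and (T2). We say that $f_N\in\HH_N$ converges \emph{strongly} to $f$ if $\sqrt{\omega_N}f_N\to\one_\Omega\sqrt\omega f$ in $L^2(\C)$. This implies locally uniform convergence in $\Omega$.

By \eqref{submean} and (T1), we have $|f(z)|\le C\|\sigma_Nf\|_N$ for $f\in\HH_N$ and $z$ in a compact subset of $\Omega$. Apply Lemma~\ref{Lem_pos} to $F=\ell_NM_N(\cdot,w)$. By \eqref{reproN},
\[
\|\sigma_NF\|_N^2+\|\sigma_NG\|_N^2\le|G(w)|\le C\|\sigma_NG\|_N .
\]
Therefore
\begin{equation}\label{apriori}
\|\sigma_N\ell_NM_N(\cdot,w)\|_N\le C
\end{equation}
locally uniformly in $w\in\Omega$. In particular the kernels $\ell_NM_N$ form a normal family in $\Omega^2$. Two propositions identify the limit.

\begin{prop}\label{Prop_closure}
\begin{itemize}
\item[(a)] $\KK_N\to\KK$ locally uniformly in $\Omega^2$. Every $G\in\HH$ is the strong limit of some $G_N\in\HH_N$. If $G(a)=0<\KK(a,a)$, one can arrange that $G_N(a)=0$.
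\item[(b)] Let $f_N\in\HH_N$ have $\|\sigma_Nf_N\|_N$ bounded and converge locally uniformly in $\Omega$ to $f$. Then $f\in\HH$ if $f\in L^2(\omega)$. In the real regime, $f\in\HH$ also if $yf\in L^2(\omega)$.
\item[(c)] In the real regime, $\|h\|\le C\|yh\|$ for all $h\in\VV$.
\end{itemize}
\end{prop}

In the real regime, fix $a\in\R\cap\Omega$ with $\KK(a,a)>0$. For $G\in\HH$ define the residual
\[
\rho(G):=\sup\big\{|\langle G,yh\rangle-\tfrac i4\overline{h(a)}|:\ h\in\VV,\ \|yh\|\le1\big\}.
\]

\begin{prop}\label{Prop_stab}\textup{(Stability)}
If $G_n\in\HH$, $\rho(G_n)\to0$ and $G_n(a)\to0$, then $G_n$ and $\kappa_N(\cdot,a)$ converge locally uniformly in $\Omega$ to the same function.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{Thm_transfer}]
(a) By Proposition~\ref{Prop_closure}(c), $\VV$ is a Hilbert space with norm $\|yh\|$. We claim that the functional $h\mapsto h(a)$ lies in the closure of the space of functionals $h\mapsto\langle yh,G\rangle$, where $G\in\HH$ and $G(a)=0$. It suffices to show that $h(a)=0$ whenever all the latter vanish at $h$.

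For such an $h$ we have $Th=\lambda\KK(\cdot,a)$ with $\lambda\in\C$. The weight $\omega$ is symmetric and $\HH$ contains $h^*(z):=\overline{h(\bar z)}$, since the same is true for each $N$. Hence
\[
\lambda h(a)=\langle Th,h^*\rangle=\int y\,h(z)h(\bar z)\,\omega\,dA=0.
\]
If $\lambda=0$, then $h=0$ by injectivity. So $h(a)=0$ in either case.

The claim provides a sequence $G_n$ as in Proposition~\ref{Prop_stab}, depending only on $\omega$, $\HH$ and $a$. Thus $\kappa_N(\cdot,a)$ converges for all $a\in\R\cap\Omega$ outside a discrete set. By normality, $\kappa_N$ converges locally uniformly in $\Omega^2$.

(b) Let $F$ be a limit point of $F_N:=\beta_NM_N(\cdot,w)$. By \eqref{apriori} and Fatou's lemma, $F\in L^2(\omega)$, so $F\in\HH$. Let $g,zg\in\HH$, and pick $a\in\Omega$ with $\KK(a,a)>0$. Approximate $(z-a)g$ strongly by functions vanishing at $a$, and divide by $z-a$. This gives $g_N\in\HH_N$ with $(1+|z|)\sqrt{\omega_N}\,g_N\to(1+|z|)\one_\Omega\sqrt\omega\,g$ in $L^2(\C)$. By \eqref{reproN},
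\[
\overline{g_N(w)}=\Big\langle\sigma_NF_N,\frac{Y_N}{\beta_N\sigma_N}\,g_N\Big\rangle_N .
\]
Here $|Y_N|/(\beta_N\sigma_N)\le2+|z|$, and $Y_N/(\beta_N\sigma_N)\to\sqrt2$ locally uniformly. So the second entry converges strongly, while the first is bounded in norm and converges locally uniformly in $\Omega$. We obtain $\overline{g(w)}=\langle F,g\rangle$. By density, $F=\KK(\cdot,w)$. Hence $\beta_NM_N\to\KK$.

In the Pfaffian for $R_{N,k}$, multiply all entries by $\beta_N\gamma_N^3$ and by the factors $e^{-\Gamma_N}$ or their conjugates. The prefactor becomes $\prod_j(-2iY_N(z_j)/\beta_N)\,\omega_N(z_j)$. The entry at $(\zeta_j,\bar\zeta_l)$ tends to $\frac i4\KK(z_j,z_l)$. By \eqref{CS}, the entries at $(\zeta_j,\zeta_l)$ and $(\bar\zeta_j,\bar\zeta_l)$ are $O(1/\beta_N)$. So the Pfaffian reduces to a determinant in the limit, and (b) follows.
\end{proof}

\subsection{Compactness}
Division by polynomials will let us absorb polynomial losses.

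\begin{lem}\label{Lem_div}
Suppose that $\omega_N\to\omega$ locally uniformly in $\Omega$ and that every element of $\HH$ is a strong limit. For each $m$ there is a polynomial $q$ of degree $m$, with zeros in $\Omega$, with the following property. If $f_N\in\HH_N$ converges locally uniformly in $\Omega$, then for large $N$
\[
f_N=h_N+qk_N,\qquad h_N,k_N\in\HH_N,
\]
where $h_N$ converges strongly to an element of $\HH$ and $k_N$ converges locally uniformly in $\Omega$.
\end{lem}
\begin{proof}
As $\dim\HH=\infty$, there are $a_1,\dots,a_m\in\Omega$ and $h^{(1)},\dots,h^{(m)}\in\HH$ with $h^{(j)}(a_l)=\delta_{jl}$. Let $q=\prod_l(z-a_l)$. Take for $h_N$ the linear combination of strong approximants of the $h^{(j)}$ that agrees with $f_N$ at the $a_l$. Its coefficients converge. The maximum principle gives the convergence of $k_N$ near the $a_l$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_closure}]
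(a) By \eqref{submean} the kernels $\KK_N$ form a normal family. By (T1) and polarisation they converge to $\KK$. Since $\|\KK_N(\cdot,a)\|_N^2=\KK_N(a,a)\to\|\KK(\cdot,a)\|^2$, the convergence $\KK_N(\cdot,a)\to\KK(\cdot,a)$ is strong. These functions span a dense subspace of $\HH$, so every element is a strong limit. To arrange $G_N(a)=0$, subtract a multiple of $\KK_N(\cdot,a)$.

We record a consequence. If $\|k_N\|_N$ is bounded and $k_N\to k$ locally uniformly in $\Omega$, then $k(a)=\lim\langle k_N,\KK_N(\cdot,a)\rangle_N=\langle k,\KK(\cdot,a)\rangle$. Hence $k\in\HH$.

(b), (c) In the real regime, \eqref{submean} on unit discs gives, for holomorphic $f$ and $0<\eps<1$,
\begin{equation}\label{unc}
\int_{\Omega\setminus B_\eps}|f|^2\omega\,dA\le C_\eps\|yf\|^2 .
\end{equation}
Here $B_\eps=\emptyset$ if $\Omega=\C$, and $B_\eps=\{-1<x<0,\ |y|<\eps\}$ if $\Omega=\mathbb H_-$. This settles the first alternative in (T2).

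Assume the second alternative, with $\widehat R_{N,1}\le C(1+|z|)^A$. The set $\{|Y_N|\le\eps(1+|z|)^{-A-2}\}$ is a thin neighbourhood of a line, and the integral of $\widehat R_{N,1}$ over it is $O(\eps)$ uniformly in $N$. For $k\in\HH_N$ we have $|k|^2\omega_N\le\|k\|_N^2\widehat R_{N,1}$. So, for small fixed $\eps$, this set carries at most half of $\|k\|_N^2$. Using \eqref{sigma} on its complement, we get
\[
\|k\|_N\le C\|(1+|z|)^{A+3}\sigma_Nk\|_N,\qquad k\in\HH_N.
\]
Apply this to the functions $k_N$ of Lemma~\ref{Lem_div}, with $m\ge A+3$. Away from the zeros of $q$ we have $(1+|z|)^m|k_N|\le C|f_N-h_N|$, and near them $k_N$ is bounded. So $\|k_N\|_N$ is bounded, and
\[
f=h+qk,\qquad h,k\in\HH.
\]
If $f\in L^2(\omega)$, then $f\in\HH$ by (T2). In the real regime, this representation shows that $f$ is square integrable on $B_\eps$. Thus $yf\in L^2(\omega)$ implies $f\in L^2(\omega)$ by \eqref{unc}. This proves (b).

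Finally, $\omega(z)\KK(z,z)\le C(1+|z|)^A$, so $\int_{B_\eps}|h|^2\omega\,dA\le C\eps\|h\|^2$ for $h\in\HH$. Together with \eqref{unc}, this proves (c).
\end{proof}

\subsection{Stability}
\begin{proof}[Proof of Proposition~\ref{Prop_stab}]
Since $|\rho(G)-\rho(G')|\le\|G-G'\|$, we may subtract a multiple of $\KK(\cdot,a)$ and assume $G_n(a)=0$. Let $F_N=\kappa_N(\cdot,a)$, and pass to any subsequence along which $F_N$ converges, say to $F$. By antisymmetry, $F_N(a)=0$.

Let $G\in\HH$ vanish at $a$, and let $G_N\to G$ strongly with $G_N(a)=0$. Put
\[
h_N:=\frac{F_N-G_N}{z-a}\in\HH_N.
\]
Because $a$ is real, $\im\big(y(z-a)\big)=y^2$. Hence \eqref{reproN} gives
\begin{equation}\label{virial}
\|yh_N\|_N^2=\im\langle y(F_N-G_N),h_N\rangle_N=\im\big(\tfrac i4\overline{h_N(a)}-\langle G_N,yh_N\rangle_N\big).
\end{equation}
The right side is at most $C\|yh_N\|_N$ by \eqref{submean}, so $\|yh_N\|_N$ is bounded. As $\sigma_N\le|y|$, Fatou's lemma and Proposition~\ref{Prop_closure}(b) show that $h:=(F-G)/(z-a)$ lies in $\VV$.

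Now let $N\to\infty$ in \eqref{virial}, using Fatou's lemma on the left and the strong convergence of $G_N$ on the right. We get $\|yh\|^2\le\rho(G)\|yh\|$, that is,
\[
\Big\|\,y\,\frac{F-G}{z-a}\Big\|\le\rho(G).
\]
By \eqref{submean}, $G_n\to F$ locally uniformly. So all limit points $F$ coincide with $\lim G_n$.
\end{proof}

\section{Wronskian structures of the limiting spaces}\label{Sec_classes}

To each class we attach a function $\psi$, which will be the limit of the obstacle functions:
\[
\text{(I), (IV): }\ 4y^2-4\dist(x,E)^2,\qquad\text{(II): }\ 4y^2-4(|y|-c/2)_+^2,\qquad\text{(V): }\ 4x_+.
\]
In class (III), put $\varsigma=\sqrt{2cz+c^4/4}$, with the principal branch, and $H(z)=c^3z+c^6/12-\frac23\varsigma^3$. Then $\sS=\{\re\varsigma\le c^2/2\}$. We set $\psi=4y^2$ on $\sS$ and $\psi=2\re H$ elsewhere. Writing $\varsigma=A+iB$, one computes
\begin{equation}\label{parab}
4y^2-2\re H=(2A-c^2)^2\Big(\frac{B^2}{c^2}+\frac{4A+c^2}{12}\Big),\qquad\partial_x\psi=-2(2cA-c^3)_+ .
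\end{equation}
Thus $2\re H\le\psi\le4y^2$. Since $A$ is non-decreasing in $x$, the function $\psi$ is concave and non-increasing in $x$. In classes (I)--(III), $4y^2-\psi$ is $C^1$, vanishes on $\sS$, and has Laplacian $2$ off $\sS$.

Call an entire function \emph{tempered} if $|f|^2\le C_m(1+|z|)^me^\psi$ for some $m\in\R$, and \emph{rapidly decreasing} if this holds for every $m\in\R$.

\begin{prop}\label{Prop_spaces}
In each class, $\KK$ in \eqref{det} is the reproducing kernel of a closed subspace $\HH\subset A^2(\omega)$. There is an isometry $U:\HH\to L^2(E)$, which is onto except in class \textup{(II)}, such that $h(z)=\int_Ee_z\,Uh\,du$. Moreover:
\begin{itemize}
\item[(a)] $\HH$ consists of the tempered functions in $L^2(\omega)$, and the rapidly decreasing functions are dense in it.
\item[(b)] If $h\in\VV$, then $Uh\in H^1(E)$, $Uh$ vanishes at the finite endpoints of $E$, and $UTh=\frac i4(Uh)'$.
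\end{itemize}
\end{prop}

We first deduce the Wronskian formula.

\begin{prop}\label{Prop_Wr}
Each of the five spaces satisfies the conditions imposed on $\HH$ in Theorem~\ref{Thm_transfer}. The limit $\kappa$ in part \textup{(a)} of that theorem is \eqref{Wr}.
\end{prop}
\begin{proof}
Proposition~\ref{Prop_spaces}(a) gives the condition on polynomial multiples in (T2), and the density of $\{g\in\HH:zg\in\HH\}$. Part (b) gives the injectivity of $T$. To identify $\kappa$ we use Proposition~\ref{Prop_stab}.

Outside class (II), $e_z\in L^1(E)\cap L^2(E)$. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and put
\[
b(u)=\frac12\int_E\sgn(u-v)e_a(v)\,dv,\qquad b_n(u)=\chi(u/n)b(u),\qquad G_n=U^{-1}b_n.
\]
Since $b$ is bounded and $b'=e_a$, we have $b_n'\to e_a$ in $L^2(E)$. For $h\in\VV$, integration by parts produces no boundary terms, and so
\[
\langle G_n,yh\rangle-\tfrac i4\overline{h(a)}=\tfrac i4\int_E(b_n'-e_a)\,\overline{Uh}\,du.
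\]
By Proposition~\ref{Prop_closure}(c), $\rho(G_n)\to0$. Furthermore,
\[
G_n(z)\to\frac12\iint_{E^2}\sgn(u-v)e_z(u)e_a(v)\,du\,dv=\frac12\int_EW(f_a,f_z)\,du,
\]
which vanishes at $z=a$.

In class (II), by \cite[Section 4.2]{BES}, the Wronskian \eqref{Wr} at $w=a$ and the kernel $\KK(z,a)$ equal
\[
\frac1{\sqrt\pi}\int_{-c}^ce^{-s^2}\sin(2s(z-a))\frac{ds}s\qquad\text{and}\qquad\frac2{\sqrt\pi}\int_{-c}^ce^{-s^2}\cos(2s(z-a))\,ds.
\]
Let $G_n$ be the first integral with $|s|<1/n$ removed. By \eqref{Fourier} below, $G_n\in\HH$, $G_n'\to\KK(\cdot,a)$ in $\HH$, and $\langle G_n,yh\rangle=\frac i4\langle G_n',h\rangle$. So again $\rho(G_n)\to0$, and $G_n(a)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_spaces}]
\emph{Classes \textup{(I)}, \textup{(IV)} and \textup{(V)}.} In (I) and (IV), multiply all functions by $e^{2z^2}$. This replaces $\omega$ by $e^{-4x^2}$ and $\psi$ by $\sup_{u\in E}(8ux-4u^2)$. In all three classes $\Omega=J+i\R$ for an interval $J$, and $\omega$ and $\psi$ now depend on $x$ only. By Plancherel's theorem in $y$, the elements of $A^2(\omega)$ are the functions
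\[
h(z)=\int b(u)e^{4uz}du,\qquad\|h\|^2=\int|b|^2m\,du<\infty,\qquad m(u):=\frac12\int_Je^{8ux}\omega(x)\,dx.
\]
One checks that $e_z(u)=m(u)^{-1/2}e^{4uz}$. So $\HH$ is the subspace where $b=0$ off $E$, and $Uh=\sqrt m\,b$.

Since $\KK(z,z)\le Ce^\psi$, all elements of $\HH$ are tempered. If $b\in C_c^\infty(E)$, integration by parts shows that $h$ is rapidly decreasing. Conversely, let $h\in A^2(\omega)$ be tempered, and let $\phi\in C_c^\infty(\R)$ be supported to the right of $\overline E$. With $\tilde\phi(z)=\int\phi(u)e^{-4uz}du$, we have
\[
\int b\phi\,du=\frac2\pi\int_\R h(x+iy)\tilde\phi(x+iy)\,dy
\]
for $x\in J$, and hence for all $x$ by Cauchy's theorem. As $\psi(x)\le8x\sup E$ for $x>0$, the right side tends to $0$ as $x\to+\infty$. The same argument applies to the left of $\overline E$. This proves (a).

If $h\in\VV$, then $b(u)e^{4ux}\in H^1(\R)$ for a.e.\ $x\in J$, and $yh=\frac i4\int(b'+4xb)e^{4uz}du$. For $g\in\HH$ with coefficient $b_1\in C_c^\infty(E)$, this gives
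\[
\langle yh,g\rangle=\frac i4\int\big(mb'+\tfrac12m'b\big)\overline{b_1}\,du=\frac i4\int(Uh)'\,\overline{Ug}\,du.
\]
Hence $UTh=\frac i4(Uh)'$. As $b\in H^1_{\rm loc}(\R)$, it vanishes at the finite endpoints of $E$, and so does $Uh$. At the endpoint $0$ in class (V), where $m(u)=1/(16u)$, this follows from $b(u)=o(\sqrt u)$.

\smallskip
\emph{Classes \textup{(II)} and \textup{(III)}.} For $h\in A^2(e^{-4y^2})$, let $\hat h(k)=\int_\R h(x)e^{-ikx}dx$. Then
\begin{equation}\label{Fourier}
\langle h,g\rangle=\frac1{4\pi^{3/2}}\int\hat h\,\overline{\hat g}\,e^{k^2/4}dk,\qquad
\langle yh,g\rangle=-\frac1{4\pi^{3/2}}\int\frac k4\,\hat h\,\overline{\hat g}\,e^{k^2/4}dk .
\end{equation}
Similarly, $yh\in L^2(\omega)$ implies $k\hat he^{k^2/8}\in L^2(\R)$. In both classes $e_z(u)=\mathsf e(z-u)$ with
\[
\hat{\mathsf e}(k)=(2\sqrt\pi)^{1/2}e^{-k^2/8}\,\Theta(k).
\]
In (II), $\Theta=\one_{[-2c,2c]}$. In (III), $\Theta=e^{ik^3/(24c^3)}$, because $\int e^{sv}\Ai(v)\,dv=e^{s^3/3}$ for $\re s>0$ \cite[9.10.13]{NIST}. Define $U$ by $h=Uh*\mathsf e$, with $\widehat{Uh}$ supported in $[-2c,2c]$ in (II), and $Uh$ supported in $(-\infty,0]$ in (III). By \eqref{Fourier}, $U$ is an isometry and (b) holds. In class (II), part (a) is the case $E=(-c/2,c/2)$ above, rotated by a right angle.

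It remains to prove (a) in class (III). The bound $|\Ai(v)|\le C|\exp(-\frac23v^{3/2})|$ and \eqref{parab} give $|\mathsf e(z-u)|^2\le Ce^{\psi(z-u)}\le Ce^{\psi(z)}$ for $u\le0$. Since $\partial_x\psi\le-1$ for large $x$, also $\KK(z,z)\le C(1+|z|)e^\psi$. So the elements of $\HH$ are tempered. The Airy equation reads $z\mathsf e=\mathsf e''/(8c^3)-\mathsf e'/4$. Hence multiplication by $z$ preserves $\{b*\mathsf e:b\in C_c^\infty(E)\}$, and these functions are rapidly decreasing.

Conversely, let $h\in A^2(\omega)$ be tempered, and write $h=b*\mathsf e$ with $b\in L^2(\R)$. For $\re s>0$, the integral $\Lambda(s)=\int_{\R+iy}h(z)e^{sz}dz$ converges and is independent of $y$. Choose the line through the point $z_s$ at which $\varsigma=c^2/2+s/(2c)$. By \eqref{parab}, $\frac12\psi+\re(sz)$ is concave along this line, with maximum at $z_s$. The maximum value is
\[
\re\big(H(z_s)+sz_s\big)=\re\big(s^2/8+s^3/(24c^3)\big).
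\]
The slope equals $\re s$ for $x\le-C(1+|s|)^4$, and is at most $-1$ for $x\ge C(1+|s|)^2$. Therefore
\[
\big|\Lambda(s)\,e^{-s^2/8-s^3/(24c^3)}\big|\le C\big(1+|s|+1/\re s\big)^{C}.
\]
The holomorphic function on the left has boundary values $(2\sqrt\pi)^{1/2}\hat b(k)$ at $s=-ik$. A function with this growth in a half-plane is the Laplace transform of a tempered distribution supported on a half-line \cite[Theorem IX.16]{RS}. Thus $b$ is supported in $(-\infty,0]$.
\end{proof}

\section{Scaling limits for general potentials}\label{Sec_limits}

\subsection{Strategy of the proof: the obstacle function}
The next proposition reduces our theorems to potential theory. Put $\psi_N(z):=N\check Q(\zeta)-2\re\Gamma_N(z)$. This function is subharmonic, and $\omega_N\le e^{-\psi_N}$ a.e.

\begin{prop}\label{Prop_obst}
Fix one of the five classes. Suppose that polynomials $\Gamma_N$, real in the real regime, can be chosen so that:
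\begin{itemize}
\item[(i)] $\omega_N\to\omega$ locally uniformly in $\Omega$, and $\omega_N\to0$ a.e.\ off $\Omega$;
\item[(ii)] $\psi_N\to\psi$ locally uniformly in $\C$;
\item[(iii)] $\widehat R_{N,1}\le C(1+|z|)^C$ on $\sS_N$ and a.e.\ in $\C$.
\end{itemize}
Then the ensemble has the scaling limit of that class. In class \textup{(I)} with $E=\R$, condition \textup{(iii)} is not needed.
\end{prop}
\begin{proof}
We first show that every $f\in\HH$ is a strong limit. We may assume that $f\ne0$ is rapidly decreasing. Let $r_N\to\infty$ so slowly that $|\psi_N-\psi|\le1$ for $|z|\le2r_N$. Let $\chi_N$ be a cut-off function equal to $1$ for $|z|\le r_N$ and to $0$ for $|z|\ge2r_N$, with bounded gradient. Put $q=z^2-1$. By H\"ormander's theorem \cite[Theorem 4.4.2]{Hor}, valid for any subharmonic weight, there is a solution of $\bar\partial d_N=qf\bar\partial\chi_N$ with
\[
\int|d_N|^2(1+|z|^2)^{-2}e^{-\psi_N}dA\le\int|qf\bar\partial\chi_N|^2e^{-\psi_N}dA\to0.
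\]
The function $F_N=\chi_Nqf-d_N$ is entire and tends to $qf$ locally uniformly. Since $N\check Q=4N\log|\zeta|+O(1)$ at infinity, $e^{\Gamma_N}F_N$ is a polynomial of degree at most $2N$. By Hurwitz's theorem, $F_N$ is divisible by a monic quadratic polynomial $q_N$ with $q_N\to q$. Then $f_N:=F_N/q_N\in\HH_N$ tends to $f$ locally uniformly in $\C$, and for $r\ge2$,
\[
\int_{|z|>r}|f_N|^2\omega_N\,dA\le C\int_{|z|>r}|f|^2e^{-\psi}dA+o(1).
\]
On $\{|z|\le r\}$ we use dominated convergence. So $f_N\to f$ strongly.

Next let $\|f_N\|_N\le1$ and $f_N\to f$ locally uniformly in $\Omega$. We claim that $f\in\HH$. Clearly $f\in A^2(\omega)$, which suffices in class (I) with $E=\R$. Otherwise write $f_N=h_N+qk_N$ as in Lemma~\ref{Lem_div}. If $m$ is large, (iii) gives $|k_N|^2\omega_N\le C$ on $\sS_N$. By (P2), $|k_N|^2\le Ce^{\psi_N}$ on $\C$. So $f$ is tempered, and $f\in\HH$ by Proposition~\ref{Prop_spaces}(a).

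These two facts and the extremal property $\KK_N(z,z)=\sup_{\|f\|_N\le1}|f(z)|^2$ give $\KK_N(z,z)\to\KK(z,z)$ in $\Omega$. Thus (T1) holds. Theorem~\ref{Thm_transfer} and Propositions~\ref{Prop_closure}(a) and \ref{Prop_Wr} complete the proof.
\end{proof}

\subsection{Free boundary scaling limits}
Put $v_N(z):=N(Q-\check Q)(\zeta)$. We use Sakai's classification \cite{Sakai}, see also \cite[Theorem 1.1]{SW}. Let $v\ge0$ solve $\Delta v=2\cdot\one_{\{v>0\}}$ in $\C$. If $\{v=0\}$ has non-empty interior, then it is the plane, a half-plane, a strip, or the convex region bounded by an ellipse or a parabola. Otherwise it is a null set, as free boundaries have zero area.

\begin{lem}\label{Lem_blow}
Assume \textup{(F1)}, and suppose that the sets $\sS_N$ meet a fixed disc. Then every subsequence has a further subsequence along which $v_N\to v$ in $C^1_{\rm loc}$ and $\one_{\sS_N}\to\one_{\{v=0\}}$ in $L^1_{\rm loc}$, where $v\ge0$ solves $\Delta v=2\cdot\one_{\{v>0\}}$.
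\end{lem}
\begin{proof}
By (P1), $v_N\ge0$, $v_N=0$ on $\sS_N$, and $\Delta v_N=(1-\one_{\sS_N})\Delta\varphi_N$. Harnack's inequality and elliptic estimates give compactness in $C^1_{\rm loc}$. If $\chi$ is a weak limit of $\one_{\sS_N}$, then $\Delta v=2(1-\chi)$. We have $\chi=0$ where $v>0$. Also $\Delta v=0$ a.e.\ on $\{v=0\}$, so $\chi=1$ there. Weak convergence of indicators to an indicator implies convergence in $L^1_{\rm loc}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_free}]
By (F3) and Lemma~\ref{Lem_blow}, $\sS=\{v=0\}$ up to a null set, for any limit point $v$. As $\sS$ has infinite area, Sakai's theorem gives the stated list. In the real regime $\sS$ is symmetric in $\R$, which restricts the motion as claimed. Now $v-(4y^2-\psi)$ is harmonic and vanishes on an open set. Hence $v_N\to4y^2-\psi$.

By (F1), the Laplacian of $\varphi_N-4y^2$ tends to $0$ locally uniformly. Subtract its logarithmic potential on slowly growing discs, and approximate the harmonic remainder by a Taylor polynomial. This gives $\Gamma_N$, real in the real regime, with $\varphi_N-2\re\Gamma_N\to4y^2$ locally uniformly. So (i) and (ii) of Proposition~\ref{Prop_obst} hold.

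By (F2) and the mean value inequality, $\widehat R_{N,1}\le eN^{2C}$ on $\sS_N$. By (P2), the same holds a.e.\ in $\C$. For $|z|\le N^\eps-1$, (F1) and \eqref{submean} give $\widehat R_{N,1}\le C'$. Together these bounds give (iii).
\end{proof}

\subsection{Almost-Hermitian scaling limits}
Write $t=t_N$. In this subsection $\zeta=x+iy$ and $\eta=x'+iy'$ are \emph{unscaled} variables, and $\mu_t$, $S_t$ are the equilibrium measure and the droplet of \eqref{QAH}.

By the domination principle, $\check Q$ is at most the obstacle function of $V$. So the sets $S_t$ are uniformly bounded as $t\to0$, and (F1) and (F2) hold. It remains to verify (F3) and to identify $\sS$.

By lower semicontinuity of the energy and uniqueness of the minimiser, $\mu_t\to\mu_V$ weakly. By (P1), $\mu_t$ has density $(1+O(t))/(4t)$ on $S_t$. Write $V'[x,x']$ for the divided difference of $V'$, and put
\[
\Phi_t(x):=\frac{V'(x)^2}{16}-\frac12\int V'[x,x']\,d\mu_t(\eta),\qquad G(\zeta):=\int\frac{d\mu_t(\eta)}{\zeta-\eta},\qquad D(\zeta):=G(\zeta)-\frac{V'(x)}4.
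\]
Then $\Phi_t\to\Phi$ in $C^1_{\rm loc}$. Since $2G=\partial\check Q$, we have $D=-iy/(2t)$ on $S_t$. On $\R$ the function $D$ is real, and $\partial_x(Q-\check Q)=-4D$.

Partial fractions give $G(\zeta)^2=2\int G(\eta)(\zeta-\eta)^{-1}d\mu_t(\eta)$, as in the one-dimensional case \cite{DKM}. Inserting the values of $G$ on $S_t$ and taking real parts, we find
\begin{equation}\label{loop}
\re D(\zeta)^2=\Phi_t(x)+J_1(\zeta)+J_2(\zeta),
\end{equation}
where
\[
J_1(\zeta):=\frac1t\int\frac{y'(y'-y)}{|\zeta-\eta|^2}\,d\mu_t(\eta),\qquad J_2(\zeta):=\frac12\int V'[x,x']\frac{(y-y')^2}{|\zeta-\eta|^2}\,d\mu_t(\eta).
\]
We shall often use $\int_\R|y-y'|\,|\zeta-\eta|^{-2}dx'=\pi$. The integrand of $J_1$ is negative only when $y'$ lies between $0$ and $y$. So the contribution to $J_1(\zeta)$ of any subset of $S_t$ is at least
\begin{equation}\label{J1}
-\frac{1+O(t)}{4t^2}\int_0^{|y|}y'\,dy'\ge-\frac{y^2}{7t^2}.
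\end{equation}

\begin{lem}\label{Lem_thin}
On $S_t$ we have $|y|\le Ct$ and $\Phi_t(x)\le Ct$. Also $J_2=O(t)$ on compact subsets of $\R$. If real points $p_N$ tend to $p$ and $\Phi(p)<0$, then $\dist(p_N,S_t)=O(t)$.
\end{lem}
\begin{proof}
Let $h=\max_{S_t}|y|$. For $|y|\le h$ and bounded $x$, we have $|J_2|\le Ch^2/t$. By \eqref{loop} and \eqref{J1},
\[
y^2/(10t^2)\le-\Phi_t(x)+Ch^2/t\qquad\text{on }S_t.
\]
Taking $|y|=h$ gives $h\le Ct$, and the first three bounds follow. Finally, $J_1(p_N)\ge|\Phi(p)|+o(1)$ by \eqref{loop}, whereas $h\le Ct$ gives $J_1(p_N)\le Ct/\dist(p_N,S_t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_AH}(a)]
Here $\gamma_N^2/(4t^2)\to1/\alpha$ and $N\gamma_N\to2\sqrt\alpha$. By Lemma~\ref{Lem_thin}, the sets $\sS_N$ lie in a fixed horizontal strip and meet a fixed disc. Let $v$ be a limit as in Lemma~\ref{Lem_blow}, and let $\sS=\{v=0\}$. Evaluating \eqref{loop} at $p_N+\gamma_Ns$ with $s\in\R$, dominated convergence gives
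\[
\frac1\alpha\int_\sS\frac{(\im z)^2}{|z-s|^2}\,dA(z)=|\Phi(p)|+\frac{(\partial_sv(s))^2}{64\alpha}.
\]
If $\sS$ had finite area, the left side would tend to $0$ as $s\to\infty$. So $\sS$ is a strip $\{|\im z|\le c/2\}$. Then $v=0$ on $\R$, and the identity reads $c^2/(4\alpha)=|\Phi(p)|$. All limits thus coincide, and Theorem~\ref{Thm_free} applies.
\end{proof}

For part (b), Lemma~\ref{Lem_thin} shows that $p_N\to b$. Translate so that $p_N=0$. Then, for some fixed $\delta>0$, no point of $S_t$ has $0<x\le2\delta$. Let $h(r):=\max\{|y|:\zeta\in S_t,\ |x|\le r\}$.

\begin{lem}\label{Lem_tip}
There are $M$ and $L$ such that, for small $t$, we have $h(r)\le Mt\sqrt r$ for all $r\ge Lt^2$, and
\begin{equation}\label{tip}
D(r)^2-D(r/2)^2=\Phi_t(r)-\Phi_t(r/2)+O(t\sqrt r),\qquad Lt^2\le r\le\delta.
\end{equation}
\end{lem}
\begin{proof}
If $M\ge2$ is large, the bound on $h$ holds for $r\ge\delta$ by Lemma~\ref{Lem_thin}. Put $L=M^6$. We argue by downward induction on dyadic scales, with constants $C$ independent of $M$.

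Let $Lt^2\le r\le\delta$, and suppose that the bound holds at all radii at least $2r$. Then $h(2r)\le r$. Consider the rectangle $\mathcal R=\{|x|\le r,\ |y|\le h(2r)\}$. Split $J_1$ into a near part, from $|x'|\le2r$, and a far part. We have three estimates.
\begin{itemize}
\item At the real points $r$ and $r/2$, the near part is at most $Ch(2r)^3/(t^2r)$, because only $x'\le0$ contributes.
\item By the symmetry of $\mu_t$, the far part is $t^{-1}\re\int_{|x'|>2r}y'^2(\zeta-\eta)^{-1}(\zeta-\bar\eta)^{-1}d\mu_t(\eta)$. Its oscillation on $\mathcal R$ is at most $Crt^{-2}\int_{2r}^\infty h(s)^3s^{-3}ds$.
\item On $\mathcal R$, we have $|J_2|\le Ct^{-1}\big(h(2r)^2+\int_{2r}^{C}h(s)^3s^{-2}ds\big)\le CM^2tr+CM^3t^2$.
\end{itemize}
Each of these quantities is at most $CM^3t\sqrt r$, which is at most $Cr$. Subtracting \eqref{loop} at $r/2$ from \eqref{loop} at $r$ gives \eqref{tip}.

Now let $\zeta\in S_t$ with $|x|\le r$. Subtract \eqref{loop} at $\zeta$ from \eqref{loop} at $r$, and use \eqref{J1} for the near part of $J_1(\zeta)$. This gives
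\[
D(r)^2+\frac{y^2}{4t^2}\le Cr+\frac{y^2}{7t^2}.
\]
Hence $h(r)^2\le10Ct^2r$. The induction closes once $M^2\ge10C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_AH}(b)]
Here $\gamma_N$ is of order $t^2$, and $16N^2\gamma_N^3\to128\sqrt\alpha$. By Lemma~\ref{Lem_tip}, each $\sS_N$ contains a point of a fixed segment of the imaginary axis. Let $v$ be a limit as in Lemma~\ref{Lem_blow}. Then $v$ vanishes somewhere on that axis. Up to a null set, $\sS=\{v=0\}$ is contained in
\begin{equation}\label{region}
\{\re z\le0,\ (\im z)^2\le C(1+|\re z|)\}.
\end{equation}
Write $v'$ for the derivative of $v$ along $\R$. Since $v_N'(s)=-4N\gamma_ND(\gamma_Ns)$, \eqref{tip} yields
\begin{equation}\label{growth}
v'(s)^2-v'(s/2)^2=64\sqrt\alpha\,\Phi'(b)\,s+O(\sqrt s),\qquad s\to+\infty.
\end{equation}

Suppose that $\sS$ is a null set or is bounded. Then $v+4\int_\sS\log|z-w|\,dA(w)$ has constant Laplacian and is bounded below. It is therefore a quadratic polynomial, and $v'(s)=As+B+O(1/s)$. The left side of \eqref{growth} is then of order $s^2$ if $A\neq0$, and bounded if $A=0$. This is a contradiction.

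By Sakai's theorem, symmetry and \eqref{region}, $\sS$ is a parabolic region opening to the left, with vertex at $0$. So it is the set in (III) for some $c$, and $v=4(\im z)^2-\psi$. By \eqref{parab}, $v'(s)^2=32c^3s+O(\sqrt s)$. Comparison with \eqref{growth} gives $c^3=4\sqrt\alpha\,\Phi'(b)$, and Theorem~\ref{Thm_free} applies.
\end{proof}

\subsection{Soft/hard and hard edge scaling limits}
\begin{proof}[Proof of Theorem~\ref{Thm_wall}]
We verify the conditions of Proposition~\ref{Prop_obst}. Let $P$ be a polynomial of degree less than $2N$ with $\int|P|^2e^{-NQ}dA=1$. By (P2), condition (iii) follows once $|P|^2e^{-NQ}\le C\gamma_N^{-2}$ on $S$. Let $d(\zeta)=\dist(\zeta,\C\setminus\Sigma)$.

(a) Here $\check Q=\check Q_0$. Applying the first two paragraphs of the proof of Theorem~\ref{Thm_free} to $Q_0$ gives (i) and (ii). Where $d\ge N^{-1/2}$, \eqref{submean} gives $|P|^2e^{-NQ}\le CN$.

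Choose $B>0$ with $\Delta Q_0\le B$ on $\Sigma$. For large $N$, the function $d^2$ is $C^{1,1}$ on the open set $\{d<N^{-1/2}\}$, and $\Delta d^2\ge\frac14\one_\Sigma$ there. So
\[
\log|P|^2-N\check Q+4BNd^2
\]
is subharmonic on this set. It tends to $-\infty$ at infinity and is at most $\log(CN)+4B$ on the boundary. The maximum principle gives the required bound.

(b) Near $p$, the function $\check Q$ equals $Q_0$ on $\Sigma$, is harmonic off $\Sigma$, and is continuous by the continuity principle for logarithmic potentials. By Kellogg's boundary regularity theorem it is $C^1$ up to $\partial\Sigma$ from outside. In particular $\lambda$ is well defined. Let $2\re\Gamma_N$ be the affine Taylor polynomial of $z\mapsto NQ_0(\zeta)$ at $0$. Since $N\gamma_N^2\to0$ and $N\gamma_N\lambda=4$, we get $\omega_N\to\one_{\mathbb H_-}$ and $\psi_N\to4x_+$, as required in (i) and (ii).

For (iii) we adapt \cite[Lemma 2.3]{CW}. At points near $S$ with $d\ge1/N$, \eqref{submean} gives $|P|^2e^{-NQ}\le CN^2$. Any other point $\zeta\in S$ is within $1/N$ of a disc $B$ of small fixed radius on which $d\ge1/N$. Let $\phi$ be harmonic outside $B$, equal to $Q_0$ on $\partial B$, and equal to $4\log|\cdot|+O(1)$ at infinity. By the maximum principle, $|P|^2\le CN^2e^{N\phi}$ outside $B$. The boundary data are uniformly $C^2$, so $\phi$ is uniformly Lipschitz and $|\phi(\zeta)-Q_0(\zeta)|\le C/N$. Hence $|P(\zeta)|^2e^{-NQ(\zeta)}\le CN^2$.
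\end{proof}

\begin{thebibliography}{99}
\bibitem{ABK} G. Akemann, S.-S. Byun and N.-G. Kang, Scaling limits of planar symplectic ensembles, \emph{SIGMA} 18 (2022), 007.
\bibitem{AP} G. Akemann and M. J. Phillips, The interpolating Airy kernels for the $\beta=1$ and $\beta=4$ elliptic Ginibre ensembles, \emph{J. Stat. Phys.} 155 (2014).
\bibitem{Ameur} Y. Ameur, Bulk universality of scaling limits for the almost Hermitian Coulomb gas, arXiv:2610.25364.
\bibitem{AB} Y. Ameur and S.-S. Byun, Almost-Hermitian random matrices and bandlimited point processes, arXiv:2101.03832.
\bibitem{AHM} Y. Ameur, H. Hedenmalm and N. Makarov, Fluctuations of eigenvalues of random normal matrices, \emph{Duke Math. J.} 159 (2011).
\bibitem{AAL} C. Atacan, N. Ayg\"un and Y.-W. Lee, Scaling limits for products of induced symplectic Ginibre matrices, arXiv:2611.25885.
\bibitem{Bender} M. Bender, Edge scaling limits for a family of non-Hermitian random matrix ensembles, \emph{Probab. Theory Related Fields} 147 (2010).
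\bibitem{Berman} R. J. Berman, Determinantal point processes and fermions on polarized complex manifolds: bulk universality, arXiv:0811.3341.
\bibitem{BC} S.-S. Byun and C. Charlier, On the almost-circular symplectic induced Ginibre ensemble, \emph{Stud. Appl. Math.} 150 (2023).
\bibitem{BE} S.-S. Byun and M. Ebke, Universal scaling limits of the symplectic elliptic Ginibre ensemble, arXiv:2108.05541.
\bibitem{BES} S.-S. Byun, M. Ebke and S.-M. Seo, Wronskian structures of planar symplectic ensembles, arXiv:2110.12196.
\bibitem{BF} S.-S. Byun and P. J. Forrester, Spherical induced ensembles with symplectic symmetry, \emph{SIGMA} 19 (2023), 033.
\bibitem{BN} S.-S. Byun and K. Noda, Scaling limits of complex and symplectic non-Hermitian Wishart ensembles, arXiv:2402.18257.
\bibitem{CW} J. Cronvall and A. Wennman, A direct approach to soft and hard edge universality for random normal matrices, arXiv:2511.18628.
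\bibitem{DKM} P. Deift, T. Kriecherbauer and K. T.-R. McLaughlin, New results on the equilibrium measure for logarithmic potentials in the presence of an external field, \emph{J. Approx. Theory} 95 (1998).
\bibitem{HM} H. Hedenmalm and N. Makarov, Coulomb gas ensembles and Laplacian growth, \emph{Proc. Lond. Math. Soc.} 106 (2013).
\bibitem{HW} H. Hedenmalm and A. Wennman, Planar orthogonal polynomials and boundary universality in the random normal matrix model, \emph{Acta Math.} 227 (2021).
\bibitem{Hor} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{Kanzieper} E. Kanzieper, Eigenvalue correlations in non-Hermitean symplectic random matrices, \emph{J. Phys. A} 35 (2002).
\bibitem{KL} B. A. Khoruzhenko and S. Lysychkin, Truncations of random symplectic unitary matrices, preprint, 2021.
\bibitem{NIST} F. W. J. Olver et al.\ (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.
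\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics II}, Academic Press, 1975.
\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.
\bibitem{Sakai} M. Sakai, Null quadrature domains, \emph{J. Analyse Math.} 40 (1981).
\bibitem{SW} A. Salib and G. S. Weiss, Classification of global solutions to the obstacle problem in the plane, arXiv:2403.18879.
\bibitem{Widom} H. Widom, On the relation between orthogonal, symplectic and unitary matrix ensembles, \emph{J. Stat. Phys.} 94 (1999).
\end{thebibliography}
\end{document}
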